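# The Capacity Regions of One-Sided MIMO and One-to-Many Gaussian Interference Channels Above a Constant SINR

Claude

*Autonomous unpublished manuscript*

**Abstract**—The capacity region of the one-sided multi-input multi-output (MIMO) Gaussian interference channel (IC) is determined exactly whenever the interfered user has a signal-to-interference-plus-noise ratio (SINR) of at least 4.93 on each of its spatial modes. The numbers of antennas are arbitrary, and the interference need not be strong, weak or aligned. A single Gaussian Han–Kobayashi scheme without time-sharing achieves each point of the region. The same is proved for a class of two-sided channels that includes the degraded MIMO IC with a full-column-rank direct link to the weaker receiver. Below the threshold, the gap to capacity vanishes as the signal-to-noise ratio of the interfered user grows, uniformly in the interference. The exact capacity region of the one-to-many IC, with any number of users, is obtained under a condition of the same kind. The converses rest on a matrix reverse entropy power inequality.

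**Index Terms**—Capacity, convex order, Fisher information, interference channel, MIMO, reverse entropy power inequality.

## I. Introduction

The central question about the Gaussian interference channel is whether rate splitting, in the form given by Han and Kobayashi (HK) [2], [3], is optimal. The classical answers concern channels on which no splitting is needed, such as the strong IC [2], [5]. The simplest channels that require it are the degraded IC of Sato [4] and the weak one-sided IC, which Costa [6] showed to be equivalent.

For these scalar channels the sum capacity [4], [7] and the corner points [8] are known, and improved outer bounds appear in [9]. Costa, Nair, Ng and Wang [10] conjectured an extremal inequality that would have given the whole region, but Liu [11] disproved it. For discrete channels the HK region can be strictly suboptimal [13]. For MIMO channels, entire capacity regions were found under very strong and aligned strong interference [14], and parts of the boundary under generally strong interference [15]. In all of these MIMO cases the interference is decoded in full.

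Approximation has had wider reach. Etkin, Tse and Wang [16] found the scalar capacity region to within one bit. Telatar and Tse [17], and Karmakar and Varanasi [1], obtained constant gaps for the MIMO IC, the latter with explicit bounds. Bresler, Parekh and Tse [18] obtained a gap that grows with the number of users for the one-to-many IC. These results leave open whether the gap is the fault of the code or of the converse.

This paper shows that, for the channels in the title, the fault lies with the converse once the SINR exceeds an absolute constant. Theorem 2 gives the exact capacity region of one-sided and mixed MIMO ICs. The channel matrices need not commute, and the interference may be strong in some directions and weak in others. Theorem 4 gives the exact capacity region of the one-to-many IC, achieved with one layer for each interfered receiver and one private layer. We do not settle the general two-sided IC, nor the one-sided IC at low SINR, where time-sharing is known to help [12]. For the latter, Theorem 3 bounds the gap.

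The difficulty in all these converses is that the desired codebook might be shaped to fit the gaps in the interfering one. If the desired signal $X$ is Gaussian with power $P$, Costa's concavity of entropy power [19] gives $I(X;X+B)\le\frac12\log(1+PJ(B))$, where $J$ is the Fisher information. This inequality is false for general $X$ [11]. Theorem 1 shows that its matrix form nevertheless holds in every dimension as soon as the SINR eigenvalues exceed 3.93. The closest earlier inequality that we know of is the reverse entropy power inequality of Courtade [20]. It involves the Fisher information of both summands, which is infinite for a codebook.

Several ingredients are borrowed. Measuring interference by its minimum mean-square error is due to Bustin and Shamai [21], and a related disturbance constraint was studied in [22]. The diagonalization in Lemma 3 comes from the MIMO wiretap channel [23]. The projection in Appendix A is modeled on log-concave projection [24]. Decomposing a martingale coupling along the faces of a convex function is familiar from martingale transport [25].

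Section II gives the model and the entropy inequalities. Section III treats the MIMO IC, Section IV treats the one-to-many IC, and Section V concludes. The main lemma is proved in the Appendices.

*Notations:* Logarithms are natural. We write $|A|$ for the determinant of a matrix, $\lambda_i(A)$ for its eigenvalues, and $\succeq$ for the positive semidefinite order. For a vector, $|x|$ is the Euclidean norm and $|x|_A^2=x^TAx$. If $A$ consists of $n\times n$ square blocks, $\overline A$ is the average of its diagonal blocks. A random vector is *smooth* if it is the sum of a square-integrable vector and an independent nondegenerate Gaussian vector. If $B$ is smooth with density $e^{-V}$, we put $\rho=\nabla V(B)$ and $J(B)=\mathbb E\rho\rho^T$.

## II. Channel Model and Mathematical Preliminaries

### A. The channel

Transmitter $i$ has $M_i$ antennas and receiver $i$ has $N_i$ antennas. In each channel use,
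$$Y_1=H_{11}X_1+H_{21}X_2+Z_1,\qquad Y_2=H_{22}X_2+H_{12}X_1+Z_2 .$$
The matrices are real and fixed, the noises are independent standard Gaussian vectors, and $\frac1n\sum_{t=1}^n\mathbb E|X_{it}|^2\le P_i$. A complex channel is a real channel with twice as many antennas. The capacity region $\mathcal C$ is the closure of the set of rate pairs achievable with vanishing average error probability.

**Definition 1.** The channel is *one-sided* if $H_{21}=0$. It is *mixed* if
$$H_{21}^T(I+H_{11}KH_{11}^T)^{-1}H_{21}\ \succeq\ H_{22}^T(I+H_{12}KH_{12}^T)^{-1}H_{22}\tag{1}$$
for all $K\succeq0$ with $\operatorname{Tr}K\le P_1$.

Condition (1) says that receiver 1 has the better view of $X_2$ whenever $X_1$ is Gaussian. It holds on a set of channels with nonempty interior. It also holds for every degraded channel, that is, when $[H_{12}\ H_{22}]=D[H_{11}\ H_{21}]$ for a contraction $D$.

We assume that $H_{22}$ has full column rank. For one-sided channels this is no restriction, since $X_2$ can be projected onto the row space of $H_{22}$.

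**Definition 2.** A region is *within $(l_1,l_2)$ of capacity* if it contains $((R_1-l_1)^+,(R_2-l_2)^+)$ for every $(R_1,R_2)\in\mathcal C$.

### B. Reverse entropy power inequalities

Let $s_*=3.9215\ldots$ be the positive root of $\log(1+s)=2s/(1+s)$, and define
$$\varphi(s)=\begin{cases}\sqrt{s_*s}\,/(1+s_*), & 0\le s\le s_*,\\[2pt] \frac12\log(1+s), & s\ge s_*.\end{cases}$$
This function is increasing, concave and differentiable on $(0,\infty)$. For $s\ge s_*$, put
$$z(s)=\frac{s}{(1+s)^2},\qquad v(s)=\frac12\log(1+s)-\frac{s}{1+s}\ \ge 0 .$$
Then
$$\tfrac12\log(1+x)\le v(s)+\sqrt{z(s)\,x}\qquad\text{for all }x\ge0.\tag{2}$$
Indeed, as a function of $\sqrt x$ the left side is convex on $[0,1]$ and concave on $[1,\infty)$. The right side is its tangent at $\sqrt s>1$, and that tangent is nonnegative at the origin.

**Lemma 1.** *Let $A,Z,X$ be independent square-integrable vectors in $\mathbb R^d$, with $Z\sim\mathcal N(0,\Sigma)$ and $\Sigma\succeq0$. Suppose that $B=A+Z$ and $A+X$ are smooth. Let $0\prec\Lambda\preceq I$ and $M\succeq 0$ satisfy*
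$$a^T\big((\log k)I-2\Sigma\Lambda\big)b\le |a|^2_M+|b|^2_{kI-\Lambda}\qquad\text{for all }k\ge1,\ a,b\in\mathbb R^d.\tag{3}$$
*Then*
$$2h(A+X)-2h(B)\le-\log|\Lambda|+\operatorname{Tr}\big(\Lambda(\operatorname{Cov}X+\Sigma)\big)+\operatorname{Tr}\big(MJ(B)\big).$$

*Proof:* See Appendices A–C. ∎

**Theorem 1.**

*(a) Let $X$ and $B$ be independent square-integrable vectors in $(\mathbb R^d)^n$, with $B$ smooth. If $K\succeq\overline{\operatorname{Cov}X}$ and $J\succeq\overline{J(B)}$, then*
$$I(X;X+B)\le n\sum_{i=1}^d\varphi\big(\lambda_i(KJ)\big).$$
*In particular, $I(X;X+B)\le\frac n2\log|I+KJ|$ if every nonzero eigenvalue of $KJ$ is at least $s_*$.*

*(b) Let $A,X,Z$ be independent square-integrable vectors in $\mathbb R^n$, with $X$ smooth, $\mathbb E|X|^2\le nP$ and $Z\sim\mathcal N(0,tI)$, $t>0$. Put $b=n/\operatorname{Tr}J(A+Z)$. If $s=(P-t)/b\ge e^2$, then*
$$h(A+X)-h(A+Z)\le\frac n2\log(1+s).$$

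*Proof:* (a) By continuity we may assume $K\succ0$. An invertible linear map applied to every block preserves both sides, so we may take $K$ and $J$ diagonal. Let $s_i=K_{ii}J_{ii}$, and let $z_i,v_i$ be the values of $z,v$ at $\max(s_i,s_*)$. Define diagonal matrices by
$$\Lambda_{ii}=e^{-2v_i},\qquad M_{ii}=z_i/\Lambda_{ii}.$$
Rescale each coordinate so that $\Lambda_{ii}K_{ii}=\sqrt{z_is_i}$. Then $M_{ii}J_{ii}=\sqrt{z_is_i}$ as well.

Inequality (2) at $x=k/\Lambda_{ii}-1$ reads $\log k\le2\sqrt{M_{ii}(k-\Lambda_{ii})}$. Hence $I_n\otimes\Lambda$ and $I_n\otimes M$ satisfy (3) with $\Sigma=0$. Lemma 1 gives
$$I(X;X+B)\le n\sum_i(v_i+\sqrt{z_is_i})=n\sum_i\varphi(s_i).$$

(b) Put $c=b(1+s)$ and $\theta=t/c$. Since $b\ge t$, we have $\theta\le1/(1+s)$. Scaling all the vectors changes neither $s$ nor $\theta$, so we may assume $\log c=2v(s)-2\theta$. Then
$$c\ge(1+s)e^{-2}\ge1+1/s .$$
Take $\Lambda=I/c$ and $M=z(s)cI$. Condition (3) becomes
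$$|\log k-2\theta|\le2\sqrt{z(s)(kc-1)} .$$
The upper bound on $\log k-2\theta$ is (2) at $x=kc-1$. The lower bound holds because $\theta\le\sqrt{z(s)/s}\le\sqrt{z(s)(c-1)}$. Lemma 1 now bounds $\frac2n[h(A+X)-h(A+Z)]$ by
$$\log c+\frac{P+t}{c}+\frac{z(s)c}{b}=\log c+\Big(\frac{s}{1+s}+2\theta\Big)+\frac s{1+s}=\log(1+s).\qquad∎$$

**Remark 1.** Both logarithmic bounds are attained by Gaussian vectors. Some threshold is necessary, since the perturbations in [11] violate the scalar logarithmic bound at SINR below $1/2$. In part (b), the vector $X$ need not contain $Z$ as an independent summand. This will let us compare receivers with different noise levels.

## III. The Capacity Region of the MIMO IC

Call $(K,Q_1,Q_2)$ *admissible* if $0\preceq K\preceq Q_1$, $Q_2\succeq0$ and $\operatorname{Tr}Q_i\le P_i$. Here $Q_i$ is the input covariance of user $i$, and $K$ is the covariance of the private part of $X_1$. Define
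$$w(K)=\frac12\log\frac{|I+H_{11}KH_{11}^T|}{|I+H_{12}KH_{12}^T|},\qquad A(K)=H_{22}^T(I+H_{12}KH_{12}^T)^{-1}H_{22},$$
and consider the constraints
$$R_1\le\tfrac12\log|I+H_{11}Q_1H_{11}^T|,\tag{4}$$
$$R_2\le\tfrac12\log|I+Q_2A(K)|,\tag{5}$$
$$R_1+R_2\le w(K)+\tfrac12\log|I+H_{12}Q_1H_{12}^T+H_{22}Q_2H_{22}^T|,\tag{6}$$
$$R_1+R_2\le\tfrac12\log|I+H_{11}Q_1H_{11}^T+H_{21}Q_2H_{21}^T|.\tag{7}$$
Let $\mathcal R^G$ be the set of nonnegative pairs that satisfy these constraints for some admissible triple. Here and below, (7) is imposed for mixed channels and omitted for one-sided channels.

### A. An inner bound via a simple HK scheme

**Lemma 2.** *For one-sided and mixed channels, $\mathcal R^G\subseteq\mathcal C$.*

*Proof:* Let $(U_1,X_1)$ and $(U_2,X_2)$ be independent. For $j\ne i$ put
$$a_i=I(X_i;Y_i|U_1,U_2),\quad d_i=I(X_i;Y_i|U_j),\quad e_i=I(X_i,U_j;Y_i|U_i),\quad g_i=I(X_i,U_j;Y_i).$$
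By [3, Theorem 2], a rate pair is achievable if, for both choices of $i$,
$$R_i\le d_i,\qquad R_1+R_2\le\min(a_i+g_j,\ e_1+e_2),\qquad 2R_i+R_j\le g_i+a_i+e_j .$$
Take $X_2\sim\mathcal N(0,Q_2)$. Let $X_1$ be the sum of $U_1\sim\mathcal N(0,Q_1-K)$ and an independent $\mathcal N(0,K)$ vector.

For a one-sided channel let $U_2$ be constant. The right sides of (4)–(6) are then $d_1$, $d_2$ and $a_1+g_2$. The other constraints are redundant, because $e_1=a_1$, $g_1=d_1$, $a_2=d_2$ and $e_2=g_2$.

For a mixed channel let $U_2=X_2$. Then $a_2=0$, and the right sides of (4)–(7) are $d_1$, $d_2$, $a_1+g_2$ and $g_1$. Condition (1), applied at $K$ and at $Q_1$, gives
$$e_1\ge a_1+d_2,\qquad g_1\ge d_1+I(X_2;Y_2).$$
Also $e_2=g_2-I(X_2;Y_2)\ge g_2-d_2$. These relations make the other three constraints redundant. ∎

### B. An explicit outer bound

Define $\mathcal R^u$ in the same way as $\mathcal R^G$, but with (5) replaced by
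$$R_2\le\sum_i\varphi\big(\lambda_i(Q_2A(K))\big).\tag{8}$$

**Lemma 3 (The Outer Bound).** *On every MIMO IC, each point of $\mathcal C$ satisfies (4), (6) and (8) for some admissible triple. For one-sided and mixed channels, $\mathcal C\subseteq\mathcal R^u$.*

*Proof:* Fix a code of length $n$ with independent uniform messages. Subtract the means of the inputs, which changes no mutual information, and put $Q_i=\overline{\operatorname{Cov}X_i^n}$. By restricting the first input to the range of $Q_1$, we may assume $Q_1\succ0$. Write
$$S=H_{12}X_1+Z_2,\qquad G_1=H_{11}^TH_{11},\qquad G_2=H_{12}^TH_{12},\qquad E=\overline{\mathbb E\operatorname{Cov}(X_1^n|S^n)} .$$
Every codeword has positive posterior probability, so $E\succ0$. Using the same linear estimator at every time gives $E\preceq(Q_1^{-1}+G_2)^{-1}$. Hence $\hat K=(E^{-1}-G_2)^{-1}$ satisfies $0\prec\hat K\preceq Q_1$. For the vector $S^n$ we have $\rho=\mathbb E[Z_2^n|S^n]$, and therefore
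$$\overline{J(S^n)}=I-H_{12}EH_{12}^T=(I+H_{12}\hat KH_{12}^T)^{-1}.\tag{9}$$

We next remove from $\hat K$ the directions in which the interference is strong. Let the columns of $O$ be orthonormal eigenvectors for the positive eigenvalues of $E^{1/2}(G_1-G_2)E^{1/2}$, and let $D$ be the diagonal matrix of these eigenvalues. Put
$$\Omega=E^{-1/2}ODO^TE^{-1/2},\qquad V=E^{1/2}O,\qquad K=V(V^T\hat K^{-1}V)^{-1}V^T,$$
with $\Omega=K=0$ if there is no positive eigenvalue. Then $0\preceq K\preceq\hat K$, because $\hat K^{-1/2}K\hat K^{-1/2}$ is an orthogonal projection. Moreover,
$$2w(K)=\log\frac{|V^T(\hat K^{-1}+G_1)V|}{|V^T(\hat K^{-1}+G_2)V|}=\log|I+D|=\log|I+\Omega E| .$$

Let $S'=\Omega^{1/2}X_1+Z'$, where $Z'$ is independent standard Gaussian noise. Since $G_2+\Omega\succeq G_1$, the observation $H_{11}X_1+Z_1$ is a stochastically degraded version of $(S,S')$. The maximum entropy bound and the concavity of $\log\det$ then give
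$$I(X_1^n;Y_1^n|X_2^n)\le I(X_1^n;S^n)+I(X_1^n;S'^n|S^n)\le I(X_1^n;S^n)+n\,w(K).\tag{10}$$

Now let the error probability tend to zero. By Fano's inequality,
$$nR_1\le I(X_1^n;Y_1^n|X_2^n)+o(n),\qquad nR_2\le I(X_2^n;Y_2^n)+o(n).$$
Up to terms that vanish with $n$, the four constraints follow.

- Constraint (4) is the point-to-point bound.
- Constraint (6) follows from (10), since $I(X_1^n;S^n)+I(X_2^n;Y_2^n)=I(X_1^n,X_2^n;Y_2^n)$.
- For (8), apply Theorem 1(a) to $Y_2=H_{22}X_2+S$ with the matrices $H_{22}Q_2H_{22}^T$ and $(I+H_{12}KH_{12}^T)^{-1}$. The latter dominates (9).
- On a mixed channel, (1) at $K=0$ gives $I(X_2^n;Y_2^n|X_1^n)\le I(X_2^n;Y_1^n|X_1^n)$. Thus $n(R_1+R_2)\le I(X_1^n,X_2^n;Y_1^n)+o(n)$, which gives (7).

The admissible triples form a compact set and the bounds are continuous, so we may pass to the limit. ∎

### C. The exact capacity region

Define the worst-case SINR per mode of user 2 by
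$$\gamma=\frac{P_2}{M_2}\,\lambda_{\min}\!\Big(H_{22}^T(I+P_1H_{12}H_{12}^T)^{-1}H_{22}\Big).$$

**Theorem 2.** *If a one-sided or mixed MIMO IC has $\gamma\ge1+s_*$, then $\mathcal C=\mathcal R^G$. When $M_2=1$, the condition $\gamma\ge s_*$ suffices.*

*Proof:* We show that $\mathcal R^u\subseteq\mathcal R^G$. Fix $K$ and $Q_1$. Apart from terms that do not involve $Q_2$, the right sides of (5), (6) and (7) are $f_l(Q_2)=\frac12\log|I+Q_2A_l|$ for $l=1,2,3$, where
$$A_1=A(K),\qquad A_2=A(Q_1),\qquad A_3=H_{21}^T(I+H_{11}Q_1H_{11}^T)^{-1}H_{21}.$$
The index $l=3$ is omitted for one-sided channels. Put $\nu=P_2/(M_2\gamma)$. Since $K\preceq Q_1\preceq P_1I$, and by (1), each $A_l\succeq I/\nu$. If $M_2=1$, the choice $Q_2=P_2$ maximizes every bound and makes (8) equal to (5), so we are done.

In general, take weights $\mu_l\ge0$ summing to one. Let $Q^\star$ maximize $\sum_l\mu_lf_l$ subject to $Q\succeq0$ and $\operatorname{Tr}Q\le P_2$. The optimality conditions give an $\omega>0$ with
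$$\sum_l\mu_l(Q^\star+A_l^{-1})^{-1}\preceq\omega I,\qquad \omega P_2=\sum_l\mu_l\operatorname{Tr}\big(Q^\star(Q^\star+A_l^{-1})^{-1}\big)<M_2 .$$
It follows that $(Q^\star+\nu I)^{-1}\preceq\omega I$, and hence
$$Q^\star\succ(P_2/M_2-\nu)I\succeq s_*\nu I .$$
So every eigenvalue of $Q^\star A_1$ exceeds $s_*$.

Let $\tilde f_1$ denote the right side of (8). It agrees with $f_1$ near $Q^\star$. It is also concave, being the trace of a concave function of $A_1^{1/2}Q_2A_1^{1/2}$. Thus $Q^\star$ is a local, and therefore a global, maximizer of the weighted sum with $\tilde f_1$ in place of $f_1$. The maximum value is unchanged.

The vectors dominated by $(f_1,f_2,f_3)(Q)$ for some feasible $Q$ form a closed convex set. We have shown that no nonnegative linear functional separates $(\tilde f_1,f_2,f_3)(Q_2)$ from this set. Hence, for every feasible $Q_2$, some feasible $Q$ satisfies $(f_1,f_2,f_3)(Q)\ge(\tilde f_1,f_2,f_3)(Q_2)$. Lemmas 2 and 3 complete the proof. ∎

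**Example 1.** Let $H_{11}=H_{22}=I_2$, $H_{21}=0$, $H_{12}=\begin{bmatrix}1&1\\0&1\end{bmatrix}$ and $P_1=10$. The cross link has singular values $1.618$ and $0.618$, so it is neither aligned strong nor aligned weak. Theorem 2 gives the capacity region for every $P_2\ge268$.

**Remark 2.** For one-sided channels the hypothesis does not involve $H_{11}$. For fixed matrices, it holds at high SNR whenever $P_2/(1+P_1)\to\infty$. It also holds for all large $P_2$, whatever the value of $P_1$, if the ranges of $H_{12}$ and $H_{22}$ intersect trivially. This is the generic situation when $N_2\ge M_1+M_2$.

### D. A vanishing gap below the threshold

Let $\gamma_0=(P_2/M_2)\lambda_{\min}(H_{22}^TH_{22})$ be the worst-case SNR per mode of user 2, and let $m_{12}$ be the rank of $H_{12}$.

**Theorem 3.** *For every one-sided or mixed channel, $\mathcal R^G$ is within $(0,\,0.09M_2)$ nats of capacity. If $\epsilon=\sqrt{8/\gamma_0}<1$, it is also within*
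$$(l_1,l_2)=\Big(\frac{m_{12}}2\log(1+\epsilon),\ \ \frac{M_2}2\log\frac1{1-\epsilon}\Big)$$
*of capacity, regardless of $P_1$ and of the other channel gains.*

*Proof:* The single-user points belong to $\mathcal R^G$, so we need only consider shifted pairs with positive coordinates. The difference $\varphi(s)-\frac12\log(1+s)$ is largest at $s=1/s_*$, where it is less than $0.09$. This proves the first claim.

For the second, start from an admissible triple. Put $\tilde G_i=K^{1/2}G_iK^{1/2}$, with $G_i$ as in Lemma 3, and
$$K'=K^{1/2}(I+\epsilon\tilde G_2)^{-1}K^{1/2},\qquad Q_2'=(1-\epsilon)Q_2+\frac{\epsilon P_2}{M_2}I .$$
Then $K'\preceq K$ and $H_{12}K'H_{12}^T\preceq I/\epsilon$. The eigenvalues of $Q_2'A(K')$ are therefore at least $\epsilon^2\gamma_0/(1+\epsilon)>s_*$, so (8) and (5) coincide for $(K',Q_1,Q_2')$. Since $Q_2\preceq Q_2'/(1-\epsilon)$, passing to $Q_2'$ lowers each bound by at most $l_2$. Passing to $K'$ does not lower (8), and
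$$w(K')=\frac12\log\frac{|I+\tilde G_1+\epsilon\tilde G_2|}{|I+(1+\epsilon)\tilde G_2|}\ge w(K)-l_1 .\qquad∎$$

## IV. The Capacity Region of the One-to-Many IC

In the scalar one-to-many IC [18], user 0 interferes with $L$ users who do not interfere with one another. Any such channel with nonzero gains can be scaled to
$$Y_0=X_0+Z_0,\qquad Y_j=X_0+X_j+Z_j\quad(1\le j\le L),$$
with power constraints $P_j$ and $Z_j\sim\mathcal N(0,t_j)$. Order the users so that $t_1\ge\dots\ge t_L$. The value $t_0>0$ is arbitrary.

**Theorem 4.** *Suppose that $P_j\ge e^2(P_0+t_1)+t_1-t_j$ for $1\le j\le L$. Then the capacity region consists of the nonnegative tuples for which there exist*
$$P_0=K_0\ge K_1\ge\dots\ge K_L\ge0,\qquad 0=r_0\le r_1\le\dots\le r_L$$
*such that*
$$R_0\le r_i+\tfrac12\log(1+K_i/t_0),\qquad 0\le i\le L,\tag{11}$$
$$R_j+r_j-r_i\le\frac12\log\frac{K_i+P_j+t_j}{K_j+t_j},\qquad 1\le j\le L,\quad 0\le i\le j.\tag{12}$$

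*Proof:* *Achievability.* Replacing each $r_i$ by $\min(r_i,R_0)$ preserves the constraints, so assume $r_L\le R_0$. Put $r_{L+1}=R_0$ and $K_{L+1}=0$. User 0 sends a superposition code whose $i$-th layer is Gaussian with power $K_{i-1}-K_i$ and rate $r_i-r_{i-1}$, for $1\le i\le L+1$. The other users send Gaussian codewords.

Receiver 0 decodes all layers jointly. Receiver $j$ decodes its own message jointly with the first $j$ layers, without requiring those layers to be unique. Classify each error event by the number $i$ of initial layers that are correct. The packing lemma [30] then gives exactly (11) and (12).

*Converse.* Fix a code, and let $S_t=X_0^n+\sqrt t\,Z^n$ with $Z^n$ standard Gaussian. Define
$$\mathsf N(t)=\frac{e^{2h(S_t)/n}}{2\pi e},\qquad K(t)=\frac n{\operatorname{Tr}J(S_t)}-t,\qquad r(t)=\frac12\log\frac{\mathsf N(t)}{K(t)+t}.$$
We use four classical facts [19], [29].

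- The Fisher information and Cramér–Rao inequalities show that $K(t)$ is nondecreasing and lies in $[0,P_0]$.
- Stam's isoperimetric inequality gives $r(t)\ge0$.
- De Bruijn's identity gives $\mathsf N'(t)=e^{2r(t)}$.
- The entropy power $\mathsf N$ is concave, so $r$ is nonincreasing.

Hence $K_i=K(t_i)$ and $r_i=r(t_i)$, for $i\ge1$, are ordered as required.

The tangent to $\mathsf N$ at $t_i$ gives $\mathsf N(t_0)\le e^{2r_i}(K_i+t_0)$. With Fano's inequality this is (11) for $i\ge1$. The case $i=0$ is the point-to-point bound.

For $1\le i\le j$, apply Theorem 1(b) with $A=X_0^n$, $X=X_j^n+Z_j^n$ and $t=t_i$. Its hypothesis holds because
$$s=\frac{P_j+t_j-t_i}{K_i+t_i}\ge e^2 .$$
We obtain
$$\tfrac1nh(Y_j^n)\le r_i+\tfrac12\log2\pi e(K_i+P_j+t_j).$$
For $i=0$ the same inequality is the maximum entropy bound. Since $nR_j\le h(Y_j^n)-h(S_{t_j})+o(n)$, this proves (12). The parameters are bounded, as $r_L\le\frac12\log(1+P_0/t_L)$, so we may pass to the limit. ∎

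**Remark 3.** The threshold does not depend on the number of users. For instance, it is met if the interference is at or above the noise at every interfered receiver and each desired signal is at least 12 dB above the interference.

## V. Conclusion

Above a constant SINR, Gaussian superposition coding achieves the entire capacity region of one-sided and mixed MIMO ICs and of the one-to-many IC. In the two-user case, the converse reads the covariance of the private message off the Fisher information matrix of the interference, for an arbitrary code. The exact region at low SINR, and that of the general two-sided channel, are not determined here.

## Appendix A: A Projection in the Convex Order

Throughout the Appendices, $B$ is a fixed smooth vector in $\mathbb R^d$ with density $f_B=e^{-V_B}$. Let $\mathcal Q$ be the class of finite convex functions of at most quadratic growth. Their subgradients grow at most linearly. Since $B$ has a Gaussian component, $\frac k2|y|^2-V_B\in\mathcal Q$ for all large $k$. We write $B\le_{cx}C$ if $\mathbb E\chi(B)\le\mathbb E\chi(C)$ for all finite convex $\chi$.

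**Lemma 4.** *Let $W-\frac12|y|^2\in\mathcal Q$. There exist $\Phi\in\mathcal Q$ and a square-integrable vector $C$ with density $f_C=e^{\Phi-W}$ such that $B\le_{cx}C$ and $\mathbb E\Phi(C)=\mathbb E\Phi(B)$. Moreover, $C$ attains the maximum in*
$$F(W):=D(f_B\|f_C)=\max_{C'}\big\{h(C')-h(B)-\mathbb EW(C')+\mathbb EW(B)\big\},\tag{13}$$
*taken over square-integrable $C'$ with $B\le_{cx}C'$.*

*Proof:* We maximize $\mathbb E\Phi(B)$ over finite convex $\Phi$ with $\int e^{\Phi-W}\le1$. Suppose $W\le c(1+|y|^2)$. Every affine minorant $\ell$ of a feasible $\Phi$ satisfies $\int e^{\ell-c|y|^2}\le e^c$. Evaluating this Gaussian integral gives $\ell\le c|y|^2+c'$, so $\Phi\le c|y|^2+c'$ uniformly.

A maximizing sequence is therefore bounded in $L^1(f_B)$. By convexity it has a locally uniformly convergent subsequence. By Fatou's lemma the limit $\Phi\in\mathcal Q$ is a maximizer, and necessarily $\int e^{\Phi-W}=1$.

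Let $\chi$ be convex and Lipschitz. Comparing $\Phi$ with the normalization of $(1-\epsilon)\Phi+\epsilon\chi$ gives
$$\mathbb E(\chi-\Phi)(B)\le\mathbb E\,\frac{e^{\epsilon(\chi-\Phi)(C)}-1}{\epsilon}.$$
The integrand is integrable at $\epsilon=1$ and decreases to $(\chi-\Phi)(C)$ as $\epsilon\downarrow0$. Hence $(\chi-\Phi)(C)$ is integrable and $\mathbb E(\chi-\Phi)(B)\le\mathbb E(\chi-\Phi)(C)$.

Taking $\chi=0$ gives $\mathbb E\Phi(C)\le\mathbb E\Phi(B)$. Taking large multiples of $\chi$ gives $\mathbb E\chi(B)\le\mathbb E\chi(C)<\infty$. By monotone approximation $B\le_{cx}C$, and so $\mathbb E\Phi(C)=\mathbb E\Phi(B)$. Since $\mathbb E|C|<\infty$, we have $\mathbb E(W-\Phi)(C)=h(C)<\infty$, so $C$ is square-integrable.

Finally, every competitor in (13) satisfies
$$h(C')\le\mathbb E(W-\Phi)(C')\le\mathbb EW(C')-\mathbb E\Phi(B),$$
with equality for $C'=C$. ∎

Let $\Phi^*$ be the Legendre transform of $\Phi$, and put $\ell_p(y)=\langle p,y\rangle-\Phi^*(p)$. Then $\ell_p\le\Phi$, with equality at $y$ exactly when $p\in\partial\Phi(y)$.

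By Strassen's theorem [26] we may couple $B$ and $C$ so that $\mathbb E[C|B]=B$. Put $T=\nabla\Phi(B)$. The nonnegative variable $\Phi(C)-\ell_T(C)$ has mean zero, so $\nabla\Phi(C)=T$ almost surely. We can therefore define
$$m=\mathbb E[B|T]=\mathbb E[C|T].$$
By Jensen's inequality, every nonnegative Borel function $\psi(p,y)$ that is convex in $y$ satisfies
$$\int\psi(\nabla\Phi(y),y)f_B(y)\,dy\le\int\psi(\nabla\Phi(y),y)f_C(y)\,dy.\tag{14}$$

## Appendix B: A Comparison of Scores

**Lemma 5.** *In the setting of Appendix A,*
$$\mathbb E\langle\nabla W(C),C-m\rangle\le\mathbb E\langle\rho,B-m\rangle\le d .$$

The proof uses the following facts about a finite convex function $\Phi$; see [28] and [27, Proposition 3.92 and Theorems 3.96 and 3.108]. Here $\mathcal H$ denotes $(d-1)$-dimensional Hausdorff measure.

1. Up to an $\mathcal H$-null set, the points where $\Phi$ is not differentiable form a countably rectifiable set $\mathcal J$. On $\mathcal J$, the subdifferential is a segment $[p_-,p_+]$, and $p_+-p_-=\lambda\nu$ with $\lambda>0$ and $\nu$ a unit normal to $\mathcal J$.
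2. The Hessian measure is $D^2\Phi=\mathsf D+\lambda\nu\nu^T\mathcal H|_{\mathcal J}$. The diffuse part $\mathsf D\succeq0$ is carried by the points of differentiability. For a unit vector $u$, the measure $u^T\mathsf Du$ is the integral, over lines parallel to $u$, of the nonatomic part of the second derivative of $\Phi$ along the line.
3. If $\Psi$ is $C^\infty$ with bounded gradient and Hessian, then
$$\operatorname{div}(\nabla\Psi\circ\nabla\Phi)=\operatorname{Tr}\big(\nabla^2\Psi(\nabla\Phi)\mathsf D\big)+\Big(\int_0^\lambda\nu^T\nabla^2\Psi(p_-+r\nu)\nu\,dr\Big)\mathcal H|_{\mathcal J}.\tag{15}$$

*Proof:* Let $f$ denote either $f_B$ or $f_C$. It is locally Lipschitz, has a finite second moment, and satisfies $|\nabla f|\le c(1+|y|)f$. For a unit vector $u$,
$$f^*(y):=\sup_{|r|\le1}f(y+ru)\le\int_{-1}^1(f+|\nabla f|)(y+ru)\,dr .$$
Since $\nabla\Phi$ grows at most linearly, $f^*$ is integrable against $u^TD^2\Phi\,u$. In particular, $f$ is integrable against $\Delta\Phi$.

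*Step 1: Reduction to the measure (15).* Write $m=m(T)$. We first show that $\partial\Phi(m(p))=\{p\}$ for almost every value $p$ of $T$. The set $\{\Phi=\ell_p\}$ is closed and convex, so it contains $m(p)$. If $p'\in\partial\Phi(m(p))$, then $\Phi-\ell_{p'}$ is nonnegative and affine on this set and vanishes at $m(p)$. It therefore vanishes at $B$ almost surely given $T=p$, which forces $p'=p$.

It follows that $m$ lies almost surely in the Borel set of differentiability points $x$ with $x=m(\nabla\Phi(x))$. For a compact subset $\mathcal K$ of this set, put
$$\Psi_{\mathcal K}(p)=\max_{x\in\mathcal K}\{\langle x,p\rangle-\Phi(x)\}.$$
When $m(p)\in\mathcal K$, it is the unique maximizer, so $\Psi_{\mathcal K}$ is differentiable at $p$ with gradient $m(p)$. Choose $\mathcal K$ inside the ball of radius $R$ with $\Pr(m\notin\mathcal K)\le\Pr(|m|>R)+R^{-3}$. Mollify $\Psi_{\mathcal K}$ and let $R\to\infty$. This shows that $m$ is an $L^2$ limit of vectors $\nabla\Psi(T)$, where $\Psi$ is convex and as in (15).

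For such $\Psi$, the measure $\pi$ in (15) is nonnegative. Integration by parts gives
$$\int\big\langle-\nabla\log f,\ y-\nabla\Psi(\nabla\Phi)\big\rangle f\,dy=d-\int f\,d\pi .$$
Also $-\nabla\log f_C(C)=\nabla W(C)-T$ and $\mathbb E\langle T,C-m\rangle=0$. It is therefore enough to prove $\int f_B\,d\pi\le\int f_C\,d\pi$. We do this separately for the two terms of (15).

*Step 2: The diffuse term.* Fix a unit vector $u$, a bounded continuous function $\omega\ge0$, and $\eta>0$. For $0<\tau\le1$, apply (14) to
$$\psi(p,y)=\frac{2\omega(p)}{\tau^2}\min_{0\le r\le\tau}\big\{(\Phi-\ell_p)(y+ru)+(\tau-r)\eta\big\}.$$
This is convex in $y$, because the expression in braces is jointly convex in $(y,r)$.

On a line $y=x+su$, let $\mu$ be the second derivative measure of $\Phi$, and let $\mu_0$ be its nonatomic part. Then
$$\psi(\nabla\Phi(y),y)=\frac{2\omega(\nabla\Phi(y))}{\tau^2}\int_0^\tau\min\{\mu((s,s+r]),\eta\}\,dr .$$
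For small $\tau$, the minimum is at least $\mu_0((s,s+r])$, locally uniformly in $s$. It is always at most $\mu_0((s,s+r])$ plus the sum of $\min\{\mu(\{s'\}),\eta\}$ over the atoms $s'$ in the interval.

The gradient $\nabla\Phi$ is continuous at points of differentiability. So, as $\tau\to0$, the lower and upper limits of the line integral of $\psi f$ lie between
$$\int f\,\omega(\nabla\Phi)\,d\mu_0\qquad\text{and}\qquad\int f\,\omega(\nabla\Phi)\,d\mu_0+\|\omega\|_\infty\sum_{s'}f(x+s'u)\min\{\mu(\{s'\}),\eta\}.$$
The line integrals are dominated by $\|\omega\|_\infty\int f^*d\mu$. Integrating over $x\in u^\perp$ and then letting $\eta\to0$ gives
$$\int(f_C-f_B)\,\omega(\nabla\Phi)\,d(u^T\mathsf Du)\ge0 .$$

For $\epsilon>0$, write the Gaussian law with covariance $\nabla^2\Psi(p)+\epsilon I$ in polar coordinates. This gives $\nabla^2\Psi(p)+\epsilon I=\int\omega_u(p)uu^Tdu$ over the unit sphere, with $\omega_u\ge0$ bounded and continuous. Integrating the last inequality over $u$ and letting $\epsilon\to0$ settles the diffuse term.

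*Step 3: The jump term.* Count each point of $\mathcal J$ with both orientations, which only doubles this term. Let $U$ be a closed ball meeting the domain of $\Phi^*$. Let $\omega\ge0$ be bounded and continuous, and suppose that for some unit vector $u$ and some $\eta>0$ it is supported in
$$\{p:\langle u,p\rangle\le a-\eta\},\qquad a=\min_{p'\in U}\langle u,p'\rangle .$$
Put $\Phi_U=\max_{p'\in U}\ell_{p'}$, and apply (14) to
$$\psi(p,y)=\frac{2\omega(p)}{\tau^2}\big(\tau+\Phi_U(y)-\ell_p(y)\big)^+ .$$

The function $g=\Phi-\Phi_U\ge0$ vanishes exactly where $\partial\Phi$ meets $U$. On a line $x+su$, let $s_0$ be the supremum of the points at which the slope of $\Phi$ is at most $a-\eta$. If there is no such point, the line contributes nothing. To the right of $s_0$ we have $\omega(\nabla\Phi)=0$. To the left we have $g'\le-\eta$, so $s_0<\infty$. The line integral of $\psi f$ is therefore at most $\|\omega\|_\infty\eta^{-1}\sup_sf(x+su)$, which is integrable in $x$.

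If $g(s_0)>0$, the line integral tends to zero with $\tau$. If $g(s_0)=0$, then for almost every line the point $s_0$ belongs to $\mathcal J$ and $[p_-,p_+]$ meets $U$. Orient the point so that $\langle u,\nu\rangle>0$, and let $p_U$ be the point of the intersection nearest to $p_-$. Here $\partial\Phi_U=\partial\Phi\cap U$, so the left derivative of $g$ is $-|p_U-p_-|\langle u,\nu\rangle$. The line integral thus tends to
$$\frac{f\,\omega(p_-)}{|p_U-p_-|\,\langle u,\nu\rangle}.$$
Conversely, every point of $\mathcal J$ with $\omega(p_-)>0$ whose segment meets $U$ is the point $s_0$ of its line. By the area formula, (14) becomes in the limit
$$\int_{\mathcal J}f_B\,\vartheta\,d\mathcal H\le\int_{\mathcal J}f_C\,\vartheta\,d\mathcal H,\qquad\vartheta=\frac{\omega(p_-)}{|p_U-p_-|}\mathbf 1\{[p_-,p_+]\cap U\ne\emptyset\}.\tag{16}$$
A partition of unity and monotone convergence extend (16) to every lower semicontinuous $\omega\ge0$ that vanishes on $U$. The inequality is trivial if $U$ misses the domain of $\Phi^*$.

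Now let $U$ have center $z$ and radius $\delta<\epsilon/2$, and take
$$\omega(p)=\frac{(z-p)^T\nabla^2\Psi(z)(z-p)}{|z-p|}\,\mathbf 1\{|z-p|>\epsilon\}.$$
Integrate (16) over $z$, and divide by the volume of a $(d-1)$-dimensional ball of radius $\delta$. Only centers within distance $\delta$ of $[p_-,p_+]$ contribute. The resulting weight on $\mathcal J$ is at most $6\lambda\sup\|\nabla^2\Psi\|$, and as $\delta\to0$ it tends to
$$\int_{\min(\epsilon,\lambda)}^\lambda\nu^T\nabla^2\Psi(p_-+r\nu)\nu\,dr .$$
Dominated convergence, first as $\delta\to0$ and then as $\epsilon\to0$, settles the jump term. ∎

## Appendix C: Proof of Lemma 1

Apply Lemma 4 with $W_0=\frac12|y|^2$. Denote the resulting objects by $\Phi_0,C_0,T_0,m_0$, and put $\xi=B-T_0$. Step 1 bounds $h(A+X)$ in terms of $F(W_0)$ and $\xi$. The remaining steps split $\xi$ into orthogonal parts, one for each level of curvature $k$, and apply (3) to each part.

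*Step 1: A test density for $A+X$.* We may assume $\mathbb EX=0$. Put $\alpha(p)=e^{|p|^2/2-\Phi_0^*(p)}$. Then
$$f_{C_0}(y)\ge\alpha(p)e^{-|y-p|^2/2}$$
for all $y$ and $p$, with equality at $(y,p)=(B,T_0)$. Let $q$ be the convolution of $f_{C_0}$ with $\mathcal N(0,\Lambda^{-1}-I)$. It is a probability density, and
$$q(y)\ge\alpha(p)|\Lambda|^{1/2}e^{-|y-p|^2_\Lambda/2}.$$
Use this with $y=A+X$ and $p=T_0$ in the bound $h(A+X)\le-\mathbb E\log q(A+X)$. Since $A+X-T_0=\xi-Z+X$ and $\mathbb E[Z|B]=\Sigma\rho$, we obtain
$$2h(A+X)-2h(B)\le-\log|\Lambda|+\operatorname{Tr}\big(\Lambda(\operatorname{Cov}X+\Sigma)\big)+\Theta,$$
where
$$\Theta=2F(W_0)-\mathbb E|\xi|^2_{I-\Lambda}-2\,\mathbb E\rho^T\Sigma\Lambda\xi .$$
It remains to prove $\Theta\le\mathbb E|\rho|_M^2$.

*Step 2: A small Jensen gap gives near-orthogonality.* Fix $\Phi\in\mathcal Q$, let $T=\nabla\Phi(B)$, and let $g(T)$ be square-integrable. We claim that, uniformly over all conditional expectations $\hat B=\mathbb E[B|\mathcal G]$,
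$$\mathbb E\,g(T)(B-\hat B)^T\to0\qquad\text{as}\qquad\mathbb E\Phi(B)-\mathbb E\Phi(\hat B)\to0.\tag{17}$$
Let $T'$ be a $\mathcal G$-measurable subgradient of $\Phi$ at $\hat B$. The Jensen gap equals $\mathbb E[\Phi(B)-\ell_{T'}(B)]$. At a point of differentiability $y$, the sets $\{p:\Phi(y)-\ell_p(y)\le\eta\}$ shrink to $\{\nabla\Phi(y)\}$ as $\eta\downarrow0$. Hence $T'\to T$ in probability as the gap tends to zero.

For continuous $g$ of compact support, (17) follows because $\mathbb E\,g(T')(B-\hat B)^T=0$. The general case follows by approximation in $L^2$, since $\mathbb E|B-\hat B|^2\le\mathbb E|B|^2$.

*Step 3: Raising the curvature.* Fix $\bar k>1$ such that $\frac{\bar k}2|y|^2-V_B$ is convex. For an integer $N$, let $k_j=(1+\delta)^j$, where $\delta$ is chosen so that $k_N=\bar k$. Define recursively
$$W_j=\frac{k_j}2|y|^2+\sum_{i<j}\beta_i\Phi_i,$$
where $\Phi_j,C_j,T_j,m_j$ are given by Appendix A applied to $W_j$. The weights $\beta_i>0$ are chosen in Step 4. Put
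$$\xi_j=B-m_j,\qquad\Gamma_j=\mathbb E\langle\rho,\xi_j\rangle,\qquad\Pi_j=\mathbb E|C_j|^2-\mathbb E|B|^2 .$$

Use $C_j$ as a competitor in (13) for $W_{j+1}$. Since $\mathbb E\Phi_j(C_j)=\mathbb E\Phi_j(B)$, the new penalty costs nothing, and
$$F(W_{j+1})\ge F(W_j)-\tfrac12\delta k_j\Pi_j .$$
Also $F(W_N)=0$. Indeed, $W_N-V_B$ is convex, so every competitor satisfies
$$h(C')-\mathbb EW_N(C')\le\mathbb E(V_B-W_N)(C')\le h(B)-\mathbb EW_N(B).$$
Therefore $2F(W_0)\le\delta\sum_{j<N}k_j\Pi_j$.

We now apply Lemma 5 to $W_j$. The martingale property gives
$$\mathbb E\langle C_j,C_j-m_j\rangle=\Pi_j+\mathbb E|\xi_j|^2 .$$
Convexity and $B\le_{cx}C_j$ give
$$\mathbb E\langle\nabla\Phi_i(C_j),C_j-m_j\rangle\ge\mathbb E\Phi_i(B)-\mathbb E\Phi_i(m_j)\ge0 .$$
Hence
$$k_j\big(\Pi_j+\mathbb E|\xi_j|^2\big)+\sum_{i<j}\beta_i\big[\mathbb E\Phi_i(B)-\mathbb E\Phi_i(m_j)\big]\le\Gamma_j\le d.\tag{18}$$
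Using $\delta\le\log(1+\delta)+\delta^2/2$ and $0\le\Gamma_j\le d$, we conclude that
$$2F(W_0)\le\sum_{j<N}\Big[\Gamma_j\log(1+\delta)-(k_{j+1}-k_j)\mathbb E|\xi_j|^2\Big]+\frac{dN\delta^2}2.\tag{19}$$

*Step 4: Orthogonal increments.* By (18), for every $j>i$ the Jensen gap of $\Phi_i$ at $m_j$ is at most $d/\beta_i$, whatever the later weights are. The function $\Phi_i$ is determined before $\beta_i$ is chosen. Put $m_{-1}=T_0$. By (17), the weights can be chosen successively so that all the matrices $\mathbb E\,m_i\xi_j^T$ with $-1\le i<j<N$ are as small as we wish. The matrices $\mathbb E\,m_j\xi_j^T$ and $\mathbb E\,T_0\xi_0^T$ vanish exactly.

Put $\xi_{-1}=\xi$, $\xi_N=0$ and $\Delta_i=\xi_{i-1}-\xi_i$ for $0\le i\le N$. Then $\xi_j=\sum_{i>j}\Delta_i$, and the matrices $\mathbb E\Delta_i\Delta_j^T$ with $i\ne j$ can be made arbitrarily small.

The second-moment matrix of $(\rho,\Delta_0,\dots,\Delta_N)$ is bounded independently of the weights. Neither $F(W_0)$ nor the second moments of $(\rho,\xi)$ depend on the weights. The right side of (19) involves only second moments. We may therefore pass to a limit point of this matrix, realize it by random vectors, and assume that $\mathbb E\Delta_i\Delta_j^T=0$ for $i\ne j$. Exchanging the order of summation in (19) then gives
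$$2F(W_0)\le\sum_{i=0}^N\Big[(\log k_i)\,\mathbb E\langle\rho,\Delta_i\rangle-(k_i-1)\mathbb E|\Delta_i|^2\Big]+\frac{dN\delta^2}2 .$$

*Step 5: Conclusion.* Let $\rho_i$ be the linear least-squares estimate of $\rho$ from $\Delta_i$. The $\rho_i$ are mutually orthogonal projections of $\rho$, so $\sum_i\mathbb E\rho_i\rho_i^T\preceq\mathbb E\rho\rho^T$. Substituting $\xi=\sum_i\Delta_i$ in $\Theta$ and applying (3), we find
$$\begin{aligned}\Theta&\le\sum_{i=0}^N\mathbb E\Big[\rho_i^T\big((\log k_i)I-2\Sigma\Lambda\big)\Delta_i-|\Delta_i|^2_{k_iI-\Lambda}\Big]+\frac{dN\delta^2}2\\&\le\sum_{i=0}^N\mathbb E|\rho_i|_M^2+\frac{dN\delta^2}2\ \le\ \mathbb E|\rho|_M^2+\frac{dN\delta^2}2 .\end{aligned}$$
Since $\bar k$ is fixed, $N\delta^2\to0$ as $N\to\infty$. This proves Lemma 1. ∎
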